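\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\M}{\mathbf M}
\newcommand{\B}{\mathbf B}
\newcommand{\Op}{\mathbf{Op}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\C}{\mathbb C}
\newcommand{\Scal}{\mathcal S}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Opers and the Hitchin fibration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Whether the opers form a section of the Hitchin fibration depends on the twistor parameter $\zeta$. We show that $\SL_2$-opers do form a section when $0<|\zeta|\leq 1/2$, on every closed Riemann surface of genus at least two. In every rank the opers meet all the fibres, but they are not a section when $|\zeta|$ is large.
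\end{abstract}

\maketitle

\section{Statement of the results}

Throughout, $X$ is a closed Riemann surface of genus $g\geq2$, with a chosen square root of its canonical bundle $K$. Write $\M_n$ for the manifold of gauge classes of irreducible flat $\SL_n(\C)$ connections, and put $\B_n=\bigoplus_{k=2}^nH^0(X,K^k)$. Given $\zeta\in\C^*$, each point of $\M_n$ is represented by
\begin{equation}\label{eqn:twistor}
\nabla=\zeta^{-1}\Phi+d_A+\zeta\Phi^*
\end{equation}
for a solution $(A,\Phi)$ of Hitchin's equations, unique up to gauge. The Hitchin fibration, seen in the complex structure with twistor parameter $\zeta$, is the map
$$
\chi_\zeta:\M_n\longrightarrow\B_n\ ,\qquad [\nabla]\longmapsto(\tr\Phi^2,\ldots,\tr\Phi^n)\ .
$$

The $\SL_n$-opers \cite{BD} form an affine space $\Op_n\subset\M_n$ with the same dimension as $\B_n$. Let
$$
\Psi_\zeta:\Op_n\longrightarrow\B_n
$$
be the restriction of $\chi_\zeta$. In the gauge theoretic approach to the geometric Langlands program, the opers support the mirror of the canonical coisotropic brane \cite{KW,NW}. That brane has full support and rank one, so duality along the Hitchin fibres suggests that $\Op_n$ is a section. The question is whether this is literally true, that is, whether $\Psi_\zeta$ is a diffeomorphism.

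At $\zeta=0$ the role of the opers is played by Hitchin's section \cite{Hit92}. The two are related by the conformal limit \cite{Gai,DFK,CW}. In that limit the Higgs bundles converge to one point of the nilpotent cone, so it gives no global information at a fixed $\zeta$. For $n=2$, the holonomy of large opers is described in \cite{Dum}, and Dumas and Wolf \cite{DuW} proved bijectivity of the analogous map which sends an oper to its bending lamination. See \cite{DN} for numerical work. To our knowledge, the question had not been decided for any $n$ and $\zeta$. We show that both answers occur.

\begin{theorem}\label{thm:section}
If $0<|\zeta|\leq1/2$, then $\Psi_\zeta:\Op_2\to\B_2$ is a diffeomorphism. Thus every Hitchin fibre, singular or not, contains exactly one oper.
\end{theorem}

The failure for large $|\zeta|$ is caused by the \emph{real opers}, those whose class in $\M_n$ is fixed by complex conjugation.

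\begin{theorem}\label{thm:general}
Let $n\geq2$.
\begin{enumerate}
\item For every $\zeta\in\C^*$, the map $\Psi_\zeta$ is proper and has degree one. If $|\zeta|\leq1$, its only zero is the uniformizing oper.
\item Let $P$ be a real oper. For all large $|\zeta|$ there is a zero $P_\zeta$ of $\Psi_\zeta$ at which $d\Psi_\zeta$ is invertible, and $P_\zeta\to P$ as $|\zeta|\to\infty$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:many}
For all $n\geq 2$ and $\zeta\in\C^*$, every Hitchin fibre contains an oper. Given $X$, $n$ and $N$, if $|\zeta|$ is large enough then every fibre over some neighborhood of $0\in\B_n$ contains at least $N$ opers. In particular, $\Op_n$ is not a section for large $|\zeta|$.
\end{corollary}

We do not expect the constant $1/2$ to be sharp. Injectivity of $\Psi_\zeta$ remains undecided for intermediate values, including $|\zeta|=1$, and for small $\zeta$ when $n\geq3$.

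\section{Preliminaries}

\subsection{Harmonic metrics}\label{sec:harmonic}
In a local coordinate $z=x+iy$ we identify a $(1,0)$-form with its coefficient. We write $\Delta=\partial_z\partial_{\bar z}$, and all integrals are taken over $X$ against $dx\,dy$. For matrices, $|M|^2=\tr MM^*$. For matrix valued $(1,0)$-forms, $\langle M,N\rangle=\int\tr MN^*$ and $\|M\|^2=\langle M,M\rangle$. If $D^A_z$ and $D^A_{\bar z}$ are the covariant derivatives of the unitary connection $A$, Hitchin's equations read
\begin{equation}\label{eqn:hitchin}
D^A_{\bar z}\Phi=0\ ,\qquad [D^A_z,D^A_{\bar z}]=-[\Phi,\Phi^*]\ .
\end{equation}

We use the following standard facts \cite{Hit87,Don,Cor,Sim94}; for arbitrary $\zeta$ see \cite{Sim97,Moc}. Formula \eqref{eqn:twistor} gives a bijection from gauge classes of solutions of \eqref{eqn:hitchin} to gauge classes of completely reducible flat connections. It is jointly continuous in $\zeta$ and the solution. On the irreducible locus it is a diffeomorphism depending smoothly on $\zeta$. The hermitian metric that puts an irreducible $\nabla$ in the form \eqref{eqn:twistor} is called \emph{harmonic}, and it depends smoothly on $\nabla$. Finally, the Hitchin map $(A,\Phi)\mapsto(\tr\Phi^k)_k$ is proper on the moduli space of all solutions.

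The phase of $\zeta$ can be absorbed into $\Phi$. This changes $\chi_\zeta$ by a complex linear automorphism of $\B_n$. From now on we therefore assume $\zeta>0$, and we set
$$
\tau=\frac{\zeta^2}{1+\zeta^2}\in(0,1)\ .
$$

\begin{lemma}\label{lem:theta}
Let $D$ be the Chern connection of $\nabla^{0,1}$ and the harmonic metric, and put $\theta=\nabla-D$. Then $\Phi=\sqrt{\tau(1-\tau)}\,\theta$, and
\begin{equation}\label{eqn:theta}
D_{\bar z}\theta=[D_z,D_{\bar z}]=\tau[\theta^*,\theta]\ .
\end{equation}
\end{lemma}

\begin{proof}
We have $D=d_A+\zeta(\Phi^*-\Phi)$, so $\theta=(\zeta+\zeta^{-1})\Phi$. By \eqref{eqn:hitchin}, $D_{\bar z}\theta=\zeta[\Phi^*,\theta]=\tau[\theta^*,\theta]$. The remaining equality expresses the flatness of $D+\theta$.
\end{proof}

Let $\sigma$ denote complex conjugation on $\M_n$.

\begin{lemma}\label{lem:conjugate}
$\chi_\zeta=\chi_{1/\zeta}\circ\sigma$.
\end{lemma}

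\begin{proof}
In unitary frames, the conjugate of \eqref{eqn:twistor} is $\zeta\Phi^{\mathsf T}+d_{\bar A}+\zeta^{-1}(\Phi^{\mathsf T})^*$. The pair $(\bar A,\Phi^{\mathsf T})$ solves \eqref{eqn:hitchin}, and transposition preserves $\tr\Phi^k$.
\end{proof}

\subsection{Opers}\label{sec:opers}
Let $E_0=\bigoplus_{j=1}^nK^{(n+1)/2-j}$. An endomorphism has \emph{degree} $k$ if it maps the $j$-th summand to the $(j-k)$-th for all $j$. For $\eta\in\C^*$, write $\eta\cdot{}$ for the operation that multiplies degree $k$ by $\eta^k$. It is conjugation by a constant diagonal gauge transformation.

The hyperbolic metric gives a diagonal metric $h_0$ on $E_0$ and a solution $(A_0,\Phi_0)$ of \eqref{eqn:hitchin}, with $\Phi_0$ principal nilpotent of degree $-1$. The Higgs bundle $(E_0,\Phi_0)$ is stable. Write $d_{A_0}=\partial_0+\dbar_0$. For $1\leq k<n$, let $\Scal_k\cong H^0(X,K^{k+1})$ be the space of holomorphic sections of $K\otimes\End E_0$ of degree $k$ that commute with $\Phi_0^*$, and put $\Scal=\bigoplus_k\Scal_k$. We need two known facts.
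\begin{itemize}
\item The map $\phi\mapsto(\tr(\Phi_0+\phi)^k)_k$ is a biholomorphism $\Scal\to\B_n$ \cite{Hit92}.
\item The connections
$$
\nabla_\phi=\Phi_0+d_{A_0}+\Phi_0^*+\phi\ ,\qquad\phi\in\Scal\ ,
$$
are flat and irreducible, and $\phi\mapsto[\nabla_\phi]$ is a proper holomorphic embedding into the moduli space of completely reducible flat connections \cite{Wen,DFK}.
\end{itemize}
The image of this embedding is $\Op_n$, the component of the space of opers determined by $K^{1/2}$. Its dimension is half that of $\M_n$. The \emph{uniformizing oper} is $[\nabla_0]$.

Let $V_j$ be the sum of the first $j$ summands of $E_0$. Then $\nabla_\phi^{0,1}$ preserves $V_j$, $\nabla_\phi^{1,0}$ maps $V_j$ into $V_{j+1}\otimes K$, and $\deg V_j=j(n-j)(g-1)$.

\begin{lemma}\label{lem:proper}
If $I\subset(0,\infty)$ is compact, the map $I\times\Op_n\to\B_n$, $(\zeta,P)\mapsto\Psi_\zeta(P)$, is proper.
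\end{lemma}

\begin{proof}
Suppose that $\Psi_{\zeta_i}(P_i)$ is bounded. Since the Hitchin map is proper, $\zeta_i$ and the corresponding solutions of \eqref{eqn:hitchin} converge along a subsequence. Then the classes $P_i$ converge among completely reducible connections, and hence in $\Op_n$.
\end{proof}

\subsection{A frame in rank two}\label{sec:frame}
Let $n=2$ and let $\nabla$ be an oper. Denote its bundle, with holomorphic structure $\nabla^{0,1}$ and harmonic metric, by $V$, and put $L=V_1$. In a coordinate $z$ there is a local holomorphic section $v$ of $L$, unique up to sign, with $\det(v,\nabla_zv)=1$. Set $t=|v|^{-2}$. Then $t|dz|$ is a conformal metric on $X$. Complete $v/|v|$ to a special unitary frame. In this frame the lower left entry of $\nabla_z$ is $t$, and we write
\begin{equation}\label{eqn:frame}
\theta=tM\ ,\qquad M=\begin{pmatrix}p&b\\a&-p\end{pmatrix}.
\end{equation}
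The functions $a$, $|b|$ and $|p|$ are defined on all of $X$.

\begin{lemma}\label{lem:curvature}
We have $\Delta\log t=t^2\kappa$, where
$$
\kappa=\tau(|a|^2-|b|^2)-|1-a|^2\ .
$$
In particular, $\int t^2\kappa=\pi(g-1)>0$.
\end{lemma}

\begin{proof}
The component of $D_zv=\nabla_zv-\theta v$ orthogonal to $v$ has length $t|1-a||v|$. By \eqref{eqn:theta}, $D_{\bar z}D_zv=\tau[\theta,\theta^*]v$. The upper left entry of $[M,M^*]$ is $|b|^2-|a|^2$. Since $v$ is holomorphic,
$$
\Delta\log|v|^2=t^2|1-a|^2+\tau t^2(|b|^2-|a|^2)\ .
$$
This is the first claim, and the second is the Gauss--Bonnet theorem.
\end{proof}

\section{Proof of Theorem \ref{thm:section}}

In this section $n=2$, and we use the notation of \S\ref{sec:frame}. We first bound $M$ pointwise. We then show that a tangent vector to $\Op_2$ in the kernel of $d\Psi_\zeta$ satisfies two integral inequalities, which together force it to vanish.

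\subsection{A Schwarz lemma}
Let $\lambda\geq\mu\geq0$ be the singular values of $M$. They are continuous functions on $X$. The next proof follows Ahlfors' method \cite{Ahl}. The inequality it uses for the larger singular value of $\Phi$ is a form of the Bochner formula for harmonic maps, as in \cite{DT}.

\begin{proposition}\label{prop:schwarz}
For every oper and every $\zeta>0$, we have $\lambda\leq1/(1-\tau)$ on $X$.
\end{proposition}

\begin{proof}
Consider a point, say $z=0$, at which $\lambda>1/(1-\tau)$. A traceless $2\times2$ matrix has zero diagonal in a suitable orthonormal basis. So there is such a basis at $0$ in which
\begin{equation}\label{eqn:antidiagonal}
M=\begin{pmatrix}0&b'\\a'&0\end{pmatrix},\qquad|a'|=\lambda\ ,\quad|b'|=\mu\ .
\end{equation}
Extend it by $A$-parallel transport along rays. In the resulting frame, the connection form vanishes at $0$, and $\partial_zA_{\bar z}=-\frac12[\Phi,\Phi^*]$ there. Since $\partial_{\bar z}\Phi=-[A_{\bar z},\Phi]$, at $0$ we obtain
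$$
\partial_{\bar z}\Phi=0\ ,\qquad\Delta\Phi=\tfrac12[[\Phi,\Phi^*],\Phi]\ .
$$
Let $f$ be the lower left entry of $\theta$ in this frame. By Lemma \ref{lem:theta} and \eqref{eqn:antidiagonal}, at $0$ we have $\partial_{\bar z}f=0$ and $\Delta f=\tau(1-\tau)t^2(\lambda^2-\mu^2)f$. The smooth function $\log(|f|/t)$ is at most $\log\lambda$, with equality at $0$. By Lemma \ref{lem:curvature}, at $0$ it satisfies
\begin{equation}\label{eqn:support}
\Delta\log(|f|/t)=t^2R\ ,\qquad\text{where}\quad R=\tau(1-\tau)(\lambda^2-\mu^2)-\kappa\ .
\end{equation}
Lemma \ref{lem:square} below gives $R\geq0$. Thus, at each point of the open set $\{\lambda>1/(1-\tau)\}$, the function $\log\lambda$ has a lower support function with nonnegative Laplacian at that point. It is therefore subharmonic on this set.

If the set is nonempty, it contains the maximum points of $\lambda$, and so $\lambda$ is constant on $X$. Each support function then has a local maximum at its point of contact, whence $R\equiv0$. By Lemma \ref{lem:square}, $\kappa\equiv0$, contrary to Lemma \ref{lem:curvature}.
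\end{proof}

\begin{lemma}\label{lem:square}
At a point where $\lambda>1/(1-\tau)$, the quantity $R$ in \eqref{eqn:support} is nonnegative. If it vanishes there, so does $\kappa$.
\end{lemma}

\begin{proof}
Let $(\alpha,\beta)$ be the components of $v/|v|$ in the basis of \eqref{eqn:antidiagonal}, and put $u=|\beta|^2$. Changing basis gives
$$
|a|=|a'\alpha^2-b'\beta^2|\geq\lambda-(\lambda+\mu)u\ .
$$
Evaluating the hermitian form $[M^*,M]$ on $v/|v|$ gives $|a|^2-|b|^2=(\lambda^2-\mu^2)(1-2u)$. Hence
$$
R=|1-a|^2-\tau(\lambda^2-\mu^2)(\tau-2u)\ .
$$
If $2u>\tau$, then $R\geq0$. Equality forces $a=1$ and $\lambda=\mu$, and so $\kappa=0$. If $2u\leq\tau$, we use $\lambda-1>\tau\lambda$ to get
$$
|a|-1>\tau\lambda-(\lambda+\mu)u\geq0\ .
$$
In this case
$$
R>\bigl(\tau\lambda-(\lambda+\mu)u\bigr)^2-\tau(\lambda^2-\mu^2)(\tau-2u)
=\bigl((\lambda+\mu)u-\tau\mu\bigr)^2\geq0\ .\qedhere
$$
\end{proof}

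\subsection{Two integral inequalities}
A tangent vector to $\Op_2$ at $\nabla$ is given by a family $\nabla+\varepsilon\phi$, where $\phi$ is a holomorphic section of $K\otimes\Hom(V/L,L)$. Locally $\phi=q\det(v,\cdot)\,v$, with $q\,dz^2$ a holomorphic quadratic differential. In the frame of \eqref{eqn:frame}, $\phi$ is strictly upper triangular with entry $q/t$.

\begin{lemma}\label{lem:bochner}
Every such $\phi$ satisfies $\int\kappa|\phi|^2\geq0$.
\end{lemma}

\begin{proof}
The expression $|q|^2t^{-4}$ is a smooth function on $X$. By Lemma \ref{lem:curvature},
$$
\Delta(|q|^2t^{-4})=t^{-4}\,|\partial_zq-4q\,\partial_z\log t|^2-4\kappa|\phi|^2\ .
$$
The left side has integral zero.
\end{proof}

Define $\gamma=|a|^2/|M|^2$ where $M\neq0$, and $\gamma=0$ elsewhere.

\begin{proposition}\label{prop:vertical}
If $d\Psi_\zeta(\phi)=0$, then $\int(\gamma-\tau)|\phi|^2\leq0$.
\end{proposition}

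\begin{proof}
Let $h$ be the harmonic metric of $\nabla$. Write that of $\nabla+\varepsilon\phi$ as $h(G_\varepsilon\,\cdot,\cdot)$, and let $s$ be the derivative of $G_\varepsilon$ at $\varepsilon=0$. It is hermitian. Put $T=[s,\theta]$. The operator $D_{\bar z}$ does not depend on $\varepsilon$, while $D_z$ becomes $G_\varepsilon^{-1}\circ D_z\circ G_\varepsilon$. The derivative of $\theta$ is therefore
\begin{equation}\label{eqn:thetadot}
\dot\theta=\phi-D_zs\ ,
\end{equation}
and the derivative of its adjoint is $\dot\theta^*+[\theta^*,s]=(\dot\theta+T)^*$. Differentiating \eqref{eqn:theta} gives
$$
D_{\bar z}\dot\theta=\tau[(\dot\theta+T)^*,\theta]+\tau[\theta^*,\dot\theta]\ .
$$
Multiply by $s$, take the trace, and integrate by parts. The result is
\begin{equation}\label{eqn:parts}
\langle\dot\theta,D_zs\rangle=\tau\langle T,\dot\theta+T\rangle+\tau\langle\dot\theta,T\rangle
=\tau\|\dot\theta+T\|^2-\tau\|\dot\theta\|^2\ .
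\end{equation}
Since $D_{\bar z}\phi=0$, Stokes' theorem also gives $\langle\phi,D_zs\rangle=0$. Combining this with \eqref{eqn:thetadot} and \eqref{eqn:parts}, we find
\begin{equation}\label{eqn:norm}
\|\phi\|^2=\langle\dot\theta,\phi\rangle=(1-\tau)\|\dot\theta\|^2+\tau\|\dot\theta+T\|^2\ .
\end{equation}

The hypothesis says that $\tr(\theta\dot\theta)=0$, so $\dot\theta$ is pointwise orthogonal to $\theta^*$. As $|\tr(\theta\phi)|=t|a||\phi|$, the component of $\phi$ orthogonal to $\theta^*$ has squared length $(1-\gamma)|\phi|^2$. By \eqref{eqn:norm} and the Cauchy--Schwarz inequality,
$$
\|\phi\|^4\leq\|\dot\theta\|^2\int(1-\gamma)|\phi|^2\leq\frac{\|\phi\|^2}{1-\tau}\int(1-\gamma)|\phi|^2\ .
$$
Hence $(1-\tau)\|\phi\|^2\leq\int(1-\gamma)|\phi|^2$, which is the claim.
\end{proof}

The last ingredient is an inequality for $2\times2$ matrices.

\begin{lemma}\label{lem:positive}
If $\tau\leq1/5$ and $\lambda\leq5/4$, then $\gamma-\tau-\frac35\kappa>0$.
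\end{lemma}

\begin{proof}
Put $r=|a|$ and $\delta=\max(0,|a|-|b|)$, so that $0\leq\delta\leq r\leq5/4$. Then
$$
\kappa\leq\tfrac15\delta(2r-\delta)-(1-r)^2\ .
$$
Next, $(\lambda-\mu)^2=|M|^2-2|p^2+ab|\geq(|a|-|b|)^2$, and so $\mu\leq5/4-\delta$. With $w=4\delta/5\in[0,1]$, this gives
$$
|M|^2=\lambda^2+\mu^2\leq\frac{25}8\Bigl(1-w+\frac{w^2}2\Bigr)\leq\frac{25}{8(1+w)}\ .
$$
Thus $\gamma\geq\frac8{25}r^2(1+\frac45\delta)$, also when $M=0$. It follows that
$$
\gamma-\tau-\tfrac35\kappa\geq\Bigl(\tfrac8{25}r^2+\tfrac35(1-r)^2-\tfrac15\Bigr)
+\Bigl(\tfrac{32}{125}r^2-\tfrac6{25}r\Bigr)\delta+\tfrac3{25}\delta^2\ .
$$
The two quadratics in $r$ have minimum values $1/115$ and $-9/160$. So the right side is at least
$$
\tfrac1{115}-\tfrac9{160}\delta+\tfrac3{25}\delta^2\geq\tfrac1{115}-\tfrac{27}{4096}>0\ .\qedhere
$$
\end{proof}

\subsection{Conclusion of the proof}
Let $\zeta\leq1/2$. Then $\tau\leq1/5$, and Proposition \ref{prop:schwarz} gives $\lambda\leq5/4$. If $d\Psi_\zeta(\phi)=0$, then Lemma \ref{lem:bochner} and Proposition \ref{prop:vertical} yield
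$$
\int\bigl(\gamma-\tau-\tfrac35\kappa\bigr)|\phi|^2\leq0\ .
$$
By Lemma \ref{lem:positive}, $\phi=0$. Since $\Op_2$ and $\B_2$ have the same dimension, $\Psi_\zeta$ is a local diffeomorphism. It is proper by Lemma \ref{lem:proper}, and hence a covering map. As $\Op_2$ is connected and $\B_2$ is simply connected, Theorem \ref{thm:section} follows.

\section{Proof of Theorem \ref{thm:general}}

\subsection{The degree}
We return to arbitrary $n$ and compare two bounds for $\|\Phi\|^2$. Put
$$
e_n=\pi\sum_{j=1}^{n-1}\deg V_j=\frac\pi6(g-1)n(n^2-1)\ .
$$

\begin{lemma}\label{lem:lower}
If $\zeta\leq1$, the Higgs field of an oper satisfies $\|\Phi\|^2\geq e_n$. Equality holds only for the uniformizing oper.
\end{lemma}

\begin{proof}
Split the flag $(V_j)$ orthogonally for the harmonic metric, and use this splitting to define degrees. Let $\Phi_k$, $A'_k$ and $A''_k$ be the parts of degree $k$ of $\Phi$, $D^A_z$ and $D^A_{\bar z}$. The last two are tensors when $k\neq0$. By \eqref{eqn:twistor}, the conditions on the flag in \S\ref{sec:opers} become
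\begin{equation}\label{eqn:flag}
A''_{-k}=-\zeta(\Phi_k)^*\quad(k\geq1)\ ,\qquad A'_{-k}=-\zeta^{-1}\Phi_{-k}\quad(k\geq2)\ .
\end{equation}
Apply the Chern--Weil formula to the connection that $A$ induces on $V_j$, and sum over $j$. An entry of degree $\pm k$ contributes for $k$ values of $j$. Using \eqref{eqn:hitchin} and then \eqref{eqn:flag}, we get
\begin{align*}
e_n&=\sum_{k\geq1}k\bigl(\|\Phi_{-k}\|^2-\|\Phi_k\|^2-\|A'_{-k}\|^2+\|A''_{-k}\|^2\bigr)\\
&=\|\Phi_{-1}\|^2-\|A'_{-1}\|^2-(\zeta^{-2}-1)\sum_{k\geq2}k\|\Phi_{-k}\|^2-(1-\zeta^2)\sum_{k\geq1}k\|\Phi_k\|^2\ .
\end{align*}
This proves the inequality. In the case of equality, $\Phi=\Phi_{-1}$ and $A'_{-1}=0$. By \eqref{eqn:flag} and unitarity, $A$ then preserves the splitting. So the Higgs bundle is the associated graded $(E_0,\zeta\Phi_0)\cong(E_0,\Phi_0)$, and the oper is gauge equivalent to $\zeta^{-1}\Phi_0+d_{A_0}+\zeta\Phi_0^*=\zeta\cdot\nabla_0$.
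\end{proof}

The opposite bound is known (see \cite{Li}). We include its short proof.

\begin{lemma}\label{lem:upper}
A solution of \eqref{eqn:hitchin} with $\Phi$ nilpotent satisfies $\|\Phi\|^2\leq e_n$.
\end{lemma}

\begin{proof}
Assume $\Phi\not\equiv0$. At a given point, choose an orthonormal basis in which $\Phi$ is strictly upper triangular. Let $\rho$ be the diagonal matrix with entries $(n+1)/2-j$. Then $\tr(\rho[\Phi,\Phi^*])\geq|\Phi|^2$ and $|\rho|^2=n(n^2-1)/12$. Away from the zeros of $\Phi$, equations \eqref{eqn:hitchin} give
$$
\Delta\log|\Phi|^2\geq\frac{|[\Phi,\Phi^*]|^2}{|\Phi|^2}\geq\frac{12}{n(n^2-1)}|\Phi|^2\ .
$$
By Gauss--Bonnet, the integral of the left side over the complement of the zeros is at most $2\pi(g-1)$.
\end{proof}

\begin{lemma}\label{lem:derivative}
The derivative of $\Psi_\zeta$ at the uniformizing oper is a complex linear isomorphism.
\end{lemma}

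\begin{proof}
Applying $\zeta\cdot{}$ to the connections of \S\ref{sec:opers}, we may parametrize $\Op_n$ by $\zeta^{-1}\Phi_0+d_{A_0}+\zeta\Phi_0^*+\phi$ with $\phi\in\Scal$. Set
$$
\dot A=\tau(\phi-\phi^*)\ ,\qquad\dot\Phi=\zeta^{-1}\tau\phi\ .
$$
Because $\phi$ is holomorphic and commutes with $\Phi_0^*$, this pair solves the linearization of \eqref{eqn:hitchin} at $(A_0,\Phi_0)$. Moreover, $\zeta^{-1}\dot\Phi+\dot A+\zeta\dot\Phi^*=\phi$. Hence $d\Psi_\zeta$ is $\tau/\zeta$ times the derivative at $0$ of Hitchin's biholomorphism $\Scal\to\B_n$.
\end{proof}

\subsection{A limit of the nilpotent cone}
We show next that a part of the fibre $\chi_\eta^{-1}(0)$ converges to $\Op_n$ as $\eta\to0$. The method of rescaling is that of \cite{DFK,CW}, where it is applied to the Hitchin section and other upward flows. For $n=2$ the statement is close to the existence of constant mean curvature surfaces far out in a hyperbolic end \cite{MP}.

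\begin{proposition}\label{prop:limit}
Let $U\subset\Scal$ be open and bounded. There are $\eta_0>0$ and a smooth map $Q:[0,\eta_0)\times U\to\M_n$ with
$$
Q(0,\phi)=[\nabla_\phi]\ ,\qquad\chi_\eta(Q(\eta,\phi))=0\quad\text{for }\eta>0\ .
$$
The Higgs bundle corresponding to $Q(\eta,\phi)$ at parameter $\eta$ tends to $(E_0,\Phi_0)$ as $\eta\to0$, uniformly on $U$.
\end{proposition}

\begin{proof}
Let $\Scal^*=\bigoplus_k\Scal_k^*$ be the complex vector space of $h_0$-adjoints of elements of $\Scal$. Take $\phi\in\Scal$, $\psi\in\Scal^*$, and a traceless endomorphism $s$ of $E_0$ of class $C^{2,1/2}$. Define
$$
d_A=\dbar_0-\psi+e^{-s}\circ(\partial_0+\phi)\circ e^s\ ,\qquad
\mathcal N(\phi,\psi,s)=F_A+[\Phi_0\wedge e^{-s}\Phi_0^*e^s]\ .
$$
Then $\mathcal N$ is a holomorphic map to the traceless $2$-forms of class $C^{0,1/2}$, and $\mathcal N(\phi,0,0)=0$. Its derivative in $s$ at the origin is a self-adjoint elliptic operator with quadratic form $\|\partial_0s\|^2+\|[\Phi_0^*,s]\|^2$. If $s$ is in the kernel, then $s^*$ is a traceless endomorphism of the stable Higgs bundle $(E_0,\Phi_0)$, so $s=0$. The implicit function theorem gives a unique small solution $s(\phi,\psi)$ of $\mathcal N=0$, holomorphic near the origin. By uniqueness,
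\begin{equation}\label{eqn:equivariant}
s(\phi,0)=0\ ,\qquad s(\eta\cdot\phi,\eta\cdot\psi)=\eta\cdot s(\phi,\psi)\quad\text{for }|\eta|=1\ .
\end{equation}

If $\psi=\phi^*$ and $s$ is hermitian, then $\mathcal N=0$ is Hitchin's equation for the Higgs bundle $(\dbar_0-\phi^*,\Phi_0)$ with the metric $h_0e^s$. Here $\Phi_0$ is holomorphic because it commutes with $\phi^*$. The implicit function theorem also applies to $e^{s/2}\mathcal Ne^{-s/2}$ on hermitian $s$. So $s(\phi,\phi^*)$ is hermitian, and it gives the harmonic metric of this nilpotent Higgs bundle.

Give $\Scal_k$ and $\Scal_k^*$ weight $k$. Expand $s=\sum s_{l,m}$, where $s_{l,m}$ is a weighted homogeneous polynomial of weight $l$ in $\phi$ and weight $m$ in $\psi$. By \eqref{eqn:equivariant}, only $m\geq1$ occurs, and the values of $s_{l,m}$ have degree $l-m$. In particular, only $|l-m|<n$ occurs. For $\phi\in U$ and small $\eta>0$, set
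$$
\hat s(\eta,\phi)=\eta^{-1}\cdot s\bigl(\eta\cdot\phi,(\eta\cdot\phi)^*\bigr)=\sum_{l,m}\eta^{2m}s_{l,m}(\phi,\phi^*)\ .
$$
On any bounded subset of $\Scal\times\Scal^*$, Cauchy's estimates bound the $C^{2,1/2}$ norm of $s_{l,m}$ by $Cr^{-l-m}\leq Cr^{-2m-n}$, for some $C$ and some $r\in(0,1)$. Hence $\hat s$ extends real analytically to $(-r,r)\times U$, with $\hat s(0,\phi)=0$.

Now form the connection \eqref{eqn:twistor}, with parameter $\eta$, for the Higgs bundle $(\dbar_0-(\eta\cdot\phi)^*,\Phi_0)$, and apply $\eta^{-1}\cdot{}$ to it. Writing $\phi=\sum\phi_k$ with $\phi_k\in\Scal_k$, we obtain
$$
\Phi_0+\dbar_0-\sum_k\eta^{2k}\phi_k^*+e^{-\hat s}\circ(\partial_0+\phi+\Phi_0^*)\circ e^{\hat s}\ .
$$
This family of flat connections is real analytic up to $\eta=0$, where it equals $\nabla_\phi$. It is therefore irreducible for small $\eta$, and its class $Q(\eta,\phi)$ has the stated properties.
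\end{proof}

\subsection{Conclusion of the proof}
Properness of $\Psi_\zeta$ is Lemma \ref{lem:proper}. Let $\zeta\leq1$. By Lemmas \ref{lem:lower} and \ref{lem:upper}, the uniformizing oper is the only zero of $\Psi_\zeta$, so the degree is one by Lemma \ref{lem:derivative}. Lemma \ref{lem:proper} shows that the degree is independent of $\zeta$. This proves part (1).

For part (2), let $P=[\nabla_{\phi_0}]$ be a real oper. We use the following theorem, due to Faltings \cite{Fal} for $n=2$ and to Dimakis and Wentworth \cite[Theorem 1.1]{DiW} for all $n$: \emph{at a real oper, $\Op_n$ is transverse to the fixed locus of $\sigma$.} Both have half the real dimension of $\M_n$, so no nonzero vector in $T_P\Op_n$ is fixed by $d\sigma$. The complex subspace $T_P\Op_n\cap T_P\,\sigma(\Op_n)$ is invariant under the antilinear involution $d\sigma$, and so it is spanned by fixed vectors. It is therefore zero, and $\Op_n$ is transverse to $\sigma(\Op_n)$ at $P$.

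Apply Proposition \ref{prop:limit} to a neighborhood of $\phi_0$. By the implicit function theorem, for small $\eta$ there is $\phi_\eta\to\phi_0$ at which the immersion $Q(\eta,\cdot)$ meets $\sigma(\Op_n)$ transversely. Put $Q_\eta=Q(\eta,\phi_\eta)$, $\zeta=1/\eta$ and $P_\zeta=\sigma(Q_\eta)$. Then $P_\zeta\in\Op_n$ and $P_\zeta\to P$. By Lemma \ref{lem:conjugate},
$$
\Psi_\zeta(P_\zeta)=\chi_\eta(Q_\eta)=0\ .
$$
The Hitchin map is a submersion near $(E_0,\Phi_0)$, since Hitchin's section passes through that point. So $\chi_\eta$ is a submersion at $Q_\eta$ for small $\eta$. By dimension, the kernel of its derivative is the tangent space to $Q(\eta,U)$, which is complementary to that of $\sigma(\Op_n)$. Hence $d\Psi_\zeta$ is invertible at $P_\zeta$. This proves Theorem \ref{thm:general}.

It remains to deduce Corollary \ref{cor:many}. A proper map of degree one is onto, which gives the first statement. For the second, it suffices by part (2) to know that $X$ carries infinitely many real opers. Tanigawa \cite{Tan} proved that grafting along a multicurve with weights in $2\pi\mathbb Z_{>0}$ is a homeomorphism of Teichm\"uller space. So each such multicurve gives a projective structure on $X$ with Fuchsian holonomy, and different weighted multicurves give different structures \cite{Gol}. These are real $\SL_2$-opers, and their $(n-1)$-st symmetric powers are distinct real $\SL_n$-opers.

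\end{document}
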